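\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Non-uniqueness of the Heat Flow from Smooth Data]{Non-uniqueness of the Harmonic Map Heat Flow from Smooth Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed Riemannian manifold of dimension at least four we find smooth maps into $\Sp^k$, $k\geq 3$, of arbitrarily small energy, whose harmonic map heat flow has several continuations. Each of them is a limit of global smooth solutions. The argument resembles that of Widmayer \cite{W} for wave maps: one approximation passes an inequality on to its limits, and a solution with a persistent singularity violates it.

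For $k\geq 4$ a compactness argument then shows that the continuations can be taken continuous in $H^1$ and subject to the local energy inequality and the monotonicity formula at all times. This gives a negative answer to Struwe's uniqueness question for smooth data on closed manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $(M,g)$ be a closed, connected Riemannian manifold of dimension $n$. For maps $u$ from $M$ to the unit sphere $\Sp^k\subset\R^{k+1}$ we consider the Dirichlet energy
\[
 E(u):=\int_M|\nabla u|^2
\]
and the Cauchy problem for the associated heat flow,
\begin{equation}\label{eq:flow}
 \partial_t u=\Delta u+|\nabla u|^2u,\qquad u(0)=u_0.
\end{equation}
The energy is critical for $n=2$ and supercritical for $n\geq 3$. Smooth data give rise to a unique smooth solution, which may blow up in finite time \cite{CD}. Chen and Struwe \cite{CS} constructed global weak solutions by penalization, relying on Struwe's monotonicity formula \cite{S}. We ask whether the data determine the flow beyond its singularities.

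For $n=2$, Freire \cite{F} proved uniqueness among weak solutions with non-increasing energy. The reverse bubbling examples of Topping \cite{T} and of Bertsch, Dal Passo and van der Hout \cite{BDH} show that this condition cannot be dropped.

For $n\geq3$ an energy inequality is not enough. Coron \cite{C} observed that a singular harmonic map, viewed as a static solution, may violate the monotonicity formula and hence differ from the penalized solution. Further examples are in \cite{BCGS,BDP}. This leaves the question, due to Struwe, of uniqueness among solutions that satisfy the monotonicity formula (see \cite{S} and the discussions in \cite{Ho,Li}).

For \emph{singular} data the answer is negative. This was shown by Hong \cite{Ho}, and expanding self-similar solutions give many more examples, see Germain and Rupflin \cite{GR}, Germain, Ghoul and Miura \cite{GGM} and the recent work of Li \cite{Li}. The known scenario for \emph{smooth} data consists of a self-similar shrinker on $\R^n$, $3\leq n\leq6$, followed by one of several expanders, see Ilmanen \cite{I} and Biernat and Bizo\'n \cite{BB}. These solutions are rotationally symmetric and have infinite energy. We are not aware of an earlier counterexample with smooth data on a closed manifold.

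\subsection{Plan of the Article}
We work on an arbitrary closed manifold of dimension $n\geq4$. Theorem \ref{thm:first} shows that for $k\geq3$ there are smooth data with several solutions of \eqref{eq:flow}, each a limit of global smooth solutions whose data converge in $C^\infty$. Among smooth maps into a great subsphere of dimension $2$ or $3$, this happens on a set that is open and dense in the $H^1$ topology. Theorem \ref{thm:second} shows that for $k\geq4$ uniqueness fails even among solutions that are continuous in $H^1$, are stationary, and satisfy the local energy inequality and the monotonicity formula at all times.

The strategy resembles that of Widmayer \cite{W}, whose work is in turn an analogue of \cite{C}. There, limits of penalized wave maps satisfy a local energy inequality, and a solution that is singular along a ray does not. Here both solutions have to satisfy all the usual inequalities, so we need a new one. We start from data with values in an equator and tilt them into a hemisphere, where the flow is smooth (section \ref{ssec:approx}). In section \ref{ssec:ineq} we prove that a topological defect of codimension four which lasts for an interval of time lifts the flow off the equator, by an amount independent of the tilt. In section \ref{ssec:data} we produce such defects from smooth data. The penalized solution remains in the equator and thus violates the inequality, which gives Theorem \ref{thm:first}.

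In section \ref{sec:compact} we prove strong compactness for flows whose density ratios lie below that of a harmonic two-sphere. In section \ref{sec:final} we check that our data lie below this threshold and deduce Theorem \ref{thm:second}.

Several ingredients have earlier sources. The instability of equator maps is due to J\"ager and Kaul \cite{JK} and also underlies \cite{Ho,GGM,Li}. Our weighted estimate, Lemma \ref{lem:weighted}, is a parabolic relative of the way Schoen and Uhlenbeck \cite{SU} combine the Bochner formula with stability. That classes in $\pi_3$ can be hidden at small cost in energy is familiar from \cite{Wh,CD}. Section \ref{sec:compact} follows the blow-up method of Lin \cite{L} and Lin and Wang \cite{LW}.

\subsection{Notation}
We write $e=|\nabla u|^2$ and $u_t=\partial_tu$, and $du(\xi)$ for the derivative along a vector field $\xi$. Backward cylinders are denoted by
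\[
 P_r(x_0,t_0):=\overline{B_r(x_0)}\times[t_0-r^2,t_0].
\]
For $m<k$ we identify $\Sp^m$ with $\Sp^k\cap(\R^{m+1}\times\{0\})$. Integrals without a domain are over $M$. Positive constants $c,C$ may change from line to line and never depend on the member of an approximating family.

We use the following standard facts freely. Smooth solutions of \eqref{eq:flow} depend continuously on their data and exist as long as $\nabla u$ is bounded. A bound for $\nabla u$ on a backward cylinder gives scale-invariant bounds for all derivatives on a smaller one with the same center. The heat kernel of $M$ is bounded below by $\exp(-C/t)$ for $0<t\leq1$, see \cite{LY}.

\section{Weak Heat Flows into a Sphere}\label{sec:weak}
\begin{definition}
A map $u:M\times[0,\infty)\to\Sp^k$ is a \emph{weak solution} of \eqref{eq:flow} if $u\in L^\infty(0,\infty;H^1)$, $u_t\in L^2(M\times(0,\infty))$, the equation holds in the sense of distributions, and $u(0)=u_0$.
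\end{definition}

\begin{remark}\label{rem:closed}
Since $|u|=1$, the equation is equivalent to $u\wedge u_t=\dv(u\wedge\nabla u)$, see \cite{Ch}. Hence a sequence of weak solutions that is bounded in the above spaces has a subsequence converging to a weak solution in $L^2(M)$, locally uniformly in time.
\end{remark}

\subsection{The Energy and the Monotonicity Formula}
For a smooth solution, a smooth function $\chi(x,t)$ and a smooth vector field $\xi$, integration by parts gives
\begin{equation}\label{eq:LE}
 \int\chi e\,\Big|_s^t+2\int_s^t\!\!\int\chi|u_t|^2=\int_s^t\!\!\int\big(e\,\partial_t\chi-2u_t\cdot du(\nabla\chi)\big),
\end{equation}
\begin{equation}\label{eq:ST}
 \int\big(e\dv\xi-2\nabla_i\xi_j\,\nabla^iu\cdot\nabla^ju\big)=2\int u_t\cdot du(\xi).
\end{equation}
The first is the local energy identity. The second computes the divergence of the stress-energy tensor and is called stationarity.

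Fix a smooth function $\sigma$ on $M\times M$ which equals the squared distance near the diagonal and is positive off the diagonal. For $0<r^2\leq\min(t_0,1)$ we set
\[
 G_\tau(x,x_0):=(4\pi\tau)^{-n/2}\exp\Big(-\frac{\sigma(x,x_0)}{4\tau}\Big),\qquad
 \Phi_u(x_0,t_0;r):=r^2\int e(\cdot,t_0-r^2)\,G_{r^2}(\cdot,x_0).
\]
The next lemma is a version of results in \cite{S,CS,Ha}. We prove it in appendix \ref{app:mono} in the form we need.

\begin{lemma}\label{lem:mono}
There are $C_1,C_2,\eps_0>0$, depending only on $M$ and $k$, such that every smooth solution with $E(u(0))\leq E_0$ has the following properties.
\begin{enumerate}
\item Let $\widetilde\Phi_u:=\exp(C_1r)\Phi_u+C_2E_0r^2$ and $\tau=t_0-t$. Then for $r<R$
\begin{equation}\label{eq:MF}
 \widetilde\Phi_u(x_0,t_0;r)+2\int_{t_0-R^2}^{t_0-r^2}\!\!\int\tau\,|u_t+du(\nabla\log G_\tau)|^2G_\tau\leq\widetilde\Phi_u(x_0,t_0;R).
\end{equation}
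\item If $2r^2\leq\min(t_0,1)$ and $\Phi_u(x,t;s)\leq\eps_0$ for all $(x,t)\in P_r(x_0,t_0)$ and $s\leq r$, then $|\nabla u(x_0,t_0)|\leq2/r$.
\end{enumerate}
\end{lemma}

\begin{definition}\label{def:suitable}
A weak solution is \emph{suitable} if
\begin{enumerate}
\item $u\in C([0,\infty);H^1)$,
\item \eqref{eq:LE} holds with ``$\leq$'' for all $0\leq s<t$ and all smooth $\chi\geq0$,
\item \eqref{eq:ST} holds for almost every $t$ and all $\xi$,
\item \eqref{eq:MF} holds for all centers and radii, with $E_0=E(u_0)$.
\end{enumerate}
\end{definition}
In particular, the energy of a suitable solution is continuous and non-increasing.

\subsection{Two Constructions of Weak Solutions}\label{ssec:approx}
Let $u_0:M\to\Sp^m$ be smooth, with $m<k$. The penalization method \cite{Ch,CS} solves
\[
 \partial_tv=\Delta v+j(1-|v|^2)v,\qquad v(0)=u_0,
\]
for $v$ with values in $\R^{k+1}$, and yields weak solutions of \eqref{eq:flow} as subsequential limits for $j\to\infty$. The last $k-m$ components of $v$ solve a linear equation with zero data. Hence \emph{penalized solutions take values in $\Sp^m$ for all time.}

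The second construction takes place in $\Sp^{m+1}$, and we take $k=m+1$ until section \ref{ssec:first}. We write
\[
 u=(u',\psi)\in\R^{m+1}\times\R,\qquad f:=(1+e)^{1/2},\qquad \mu(t):=\min_M\psi(\cdot,t).
\]
For smooth solutions the Bochner formula reads
\[
 \tfrac12(\partial_t-\Delta)e=-|\nabla du|^2-\mathrm{Ric}(\nabla u,\nabla u)+e^2-\sum_{i,j}(\nabla_iu\cdot\nabla_ju)^2 .
\]
The last sum is at least $e^2/n$, and $|\nabla f|\leq|\nabla du|$. With $\theta:=1-1/n$ we therefore have
\begin{equation}\label{eq:fpsi}
 (\partial_t-\Delta)f\leq\theta f^3+Cf,\qquad (\partial_t-\Delta)\psi=(f^2-1)\psi .
\end{equation}
This implies the classical fact that the flow is smooth in an open hemisphere.

\begin{lemma}\label{lem:hemi}
If $u(0)$ is smooth and $\mu(0)>0$, then the smooth solution is global, $\mu$ is non-decreasing, and for $0\leq s<t$
\begin{equation}\label{eq:grad}
 \max_M|\nabla u(t)|^2\leq C\mu(s)^{-2}\Big(1+\frac1{t-s}\Big).
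\end{equation}
If moreover $t-s\leq1$, then
\begin{equation}\label{eq:spread}
 \mu(t)\geq\exp\Big(-\frac C{t-s}\Big)\int\psi(s).
\end{equation}
\end{lemma}
\begin{proof}
By the maximum principle $\psi$ stays positive, so it is a supersolution of the heat equation. This gives the monotonicity of $\mu$ and \eqref{eq:spread}. By \eqref{eq:fpsi}, after time $s$ the quotient $h=f/\psi$ satisfies
\[
 (\partial_t-\Delta)h\leq2\nabla\log\psi\cdot\nabla h+Ch-\tfrac1n\mu(s)^2h^3 .
\]
Comparison with the corresponding ordinary differential equation gives \eqref{eq:grad}, and hence global existence.
\end{proof}

For $0<\eps<1$ let $u_\eps=(u_\eps',\psi_\eps)$ be the global smooth solution with
\begin{equation}\label{eq:tilt}
 u_\eps(0)=(u_0\cos\eps,\ \sin\eps).
\end{equation}
By \eqref{eq:LE} with $\chi=1$ and Remark \ref{rem:closed}, along a sequence $\eps\to0$ these converge to a weak solution with datum $u_0$. We call any such limit a \emph{tilted solution}. By lower semicontinuity it satisfies
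\begin{equation}\label{eq:EI}
 E(u(t))+2\int_0^t\!\!\int|u_t|^2\leq E(u_0)\qquad\text{for all }t\geq0 .
\end{equation}

\subsection{An Inequality for Flows in a Hemisphere}\label{ssec:ineq}
The main estimate is the following. Its proof is a computation, which we give in appendix \ref{app:weighted}.

\begin{lemma}\label{lem:weighted}
There is $\kappa\in(0,1)$, depending only on $n$, such that with $\gamma:=\kappa/16$ every smooth solution with $\psi>0$ satisfies
\[
 \frac d{dt}\int f^{2+\kappa}\psi^{-\gamma}+c\int f^{4+\kappa}\psi^{-\gamma}\leq C\int f^{2+\kappa}\psi^{-\gamma}.
\]
\end{lemma}
What matters is that the exponent $4+\kappa$ exceeds four and that $\gamma$ is small compared to $\kappa$.

Let $D:=\overline{B^3}\times[0,1]\subset\R^4$, and let $D'$ be the closed unit ball of $\R^{n-4}$ (a point if $n=4$). A \emph{box} is a smooth embedding $\iota:D\times D'\to M$. Its \emph{slices} are the sets $\iota(D\times\{\zeta\})$, $\zeta\in D'$.

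\begin{proposition}[Lower Bound for the Height]\label{prop:height}
Let $\iota$ be a box and $0<t_2-t_1\leq1$. Let $u$ be as in Lemma \ref{lem:hemi}, and suppose that for each $t\in[t_1,t_2]$ every slice contains a point where $\psi(\cdot,t)=1$. Then
\begin{equation}\label{eq:height}
 \mu(t_2)\geq\exp\Big(-\frac{C}{t_2-t_1}\Big),
\end{equation}
where $C$ depends only on $M$ and $\iota$.
\end{proposition}
\begin{proof}
Let $[s,s+3h]\subset[t_1,t_2]$, and put $q:=2+\kappa/2$ and $a:=(t-s)f^2$. On this time interval $\mu(s)\leq\psi\leq1$, so Lemma \ref{lem:weighted} gives
\begin{align*}
 \frac d{dt}\Big((t-s)^q\int f^{2+\kappa}\psi^{-\gamma}\Big)&\leq\int\psi^{-\gamma}\big(Ca^{q-1}-ca^q\big)\\
 &\leq C\mu(s)^{-\gamma}-\frac c2(t-s)^q\int f^{4+\kappa}.
\end{align*}
Integrating over $[s,s+2h]$ we find a time $t\in[s+h,s+2h]$ with
\[
 \int|\nabla\psi(t)|^{4+\kappa}\leq A:=Ch^{-q}\mu(s)^{-\gamma},
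\]
and we may assume $A\geq1$.

By Fubini's theorem, for at least half of the $\zeta\in D'$ the corresponding integral over the slice is at most $CA$. By Morrey's inequality in dimension four, on such a slice $\psi(t)$ is H\"older continuous with exponent $\kappa/(4+\kappa)$ and constant $CA^{1/(4+\kappa)}$. It takes the value $1$ there, so it is at least $1/2$ on the intersection of the slice with a ball of radius $cA^{-1/\kappa}$ centered in the slice. Consequently
\[
 \int\psi(t)\geq cA^{-4/\kappa}\geq c\,h^{4q/\kappa}\mu(s)^{1/4}.
\]
By \eqref{eq:spread}, the function $L:=\log(1/\mu)$ thus satisfies
\[
 L(s+3h)\leq\tfrac14L(s)+C/h .
\]
We apply this between the consecutive times $t_1+2^{-j}(t_2-t_1)$, $0\leq j\leq J$. As $L$ is non-increasing, we obtain
\[
 L(t_2)\leq4^{-J}L(t_1)+\frac C{t_2-t_1}\sum_{j\geq0}4^{-j}2^j .
\]
Since $L(t_1)$ is finite, the claim follows as $J\to\infty$.
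\end{proof}

\subsection{Special Initial Data}\label{ssec:data}
The hypothesis of Proposition \ref{prop:height} will be forced by topology.

\begin{definition}
A map $\bar u\in H^1(M;\Sp^m)$ has a \emph{defect} in the box $\iota$ if it is smooth in a neighborhood of $K:=\iota(\partial D\times D')$ and none of the maps $\bar u\circ\iota(\cdot,\zeta):\partial D\to\Sp^m$ is homotopic to a constant.
\end{definition}

A smooth map has no defect. The next lemma shows that if it is close in $H^1$ to a map with a defect, then its flow soon acquires one.

\begin{lemma}\label{lem:persist}
Let $\bar u$ have a defect in $\iota$. For all sufficiently small $T>0$ the following holds. If $u$ is as in Lemma \ref{lem:hemi} and $\|u(0)-\bar u\|_{H^1}<T^n$, then for each $t\in[T,2T]$ every slice contains a point where $\psi(\cdot,t)=1$.
\end{lemma}
\begin{proof}
Here constants may depend on $\bar u$, but not on $T$. Let $K'$ be a compact neighborhood of $K$ near which $\bar u$ is smooth. For $x_0\in K'$ and $T/2\leq t_0\leq3T$ we have
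\[
 \Phi_u(x_0,t_0;\sqrt{t_0})\leq2t_0\int|\nabla\bar u|^2G_{t_0}+CT^{1-n/2}T^{2n}\leq CT .
\]
By \eqref{eq:MF} it follows that for these centers
\begin{equation}\label{eq:smallPhi}
 \Phi_u(x_0,t_0;r)\leq CT\qquad\text{for all }r^2\leq t_0 .
\end{equation}

Fix $x_0\in K$, and let $B:=B_\ell(x_0)$ with $\ell:=\sqrt T/12$. Lemma \ref{lem:mono}(2) with $r^2=T/2$ gives $|\nabla u|\leq3/\sqrt T$ on $B\times[T,2T]$. Hence $|u(x,t)-u(x_0,t)|\leq1/4$ on this set. Next, \eqref{eq:smallPhi} with $t_0=3T$ gives $\int_Be(t)\leq C\ell^n$ for $0\leq t\leq2T$. Take $\chi\in C_c^\infty(B)$ with $\chi\geq0$, $\int\chi=1$ and $\chi+\ell|\nabla\chi|\leq C\ell^{-n}$. By \eqref{eq:flow},
\[
 \Big|\frac d{dt}\int\chi u\Big|\leq\int\big(|\nabla\chi||\nabla u|+\chi e\big)\leq\frac C\ell\qquad\text{on }[0,2T].
\]
Moreover $|\int\chi u(0)-\bar u(x_0)|\leq C\sqrt T$. Altogether, for small $T$,
\[
 |u-\bar u|\leq\tfrac14+C\sqrt T<\tfrac12\qquad\text{on }K\times[T,2T].
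\]

At these times $u'/|u'|$ is therefore homotopic to $\bar u$ on the boundary of each slice. It cannot extend continuously over the slice, so $u'$ vanishes somewhere in it. At such a point $\psi=1$.
\end{proof}

We now construct maps with defects as limits of smooth maps. They carry a non-trivial element of $\pi_3(\Sp^m)$ on the cross-sections of a tube, part of which shrinks to width zero.

\begin{lemma}\label{lem:tube}
Let $n\geq4$, $m\in\{2,3\}$, $\varphi\in C^\infty(M;\Sp^m)$ and $\delta>0$. There are a map $\bar u$ with a defect and $\|\bar u-\varphi\|_{H^1}<\delta$, and maps $\varphi_\beta\in C^\infty(M;\Sp^m)$ with $\varphi_\beta\to\bar u$ in $H^1$ as $\beta\downarrow0$.

For $m=3$ we can arrange in addition that
\begin{equation}\label{eq:pointwise}
 |\nabla\varphi_\beta|^2\leq\tfrac72\dist(\cdot,\Gamma)^{-2}+C,
\end{equation}
where $\Gamma$ is a closed submanifold of codimension three, and $\Gamma$ and $C$ do not depend on $\beta$.
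\end{lemma}
\begin{proof}
After a small change in $H^1$ we may assume that $\varphi$ equals a constant $p$ on a coordinate ball. Let $\Gamma$ be a standard $(n-3)$-sphere in this ball. Its normal bundle is trivial. The normal exponential map and an orthonormal frame give coordinates $(y,z)\in B^3_\rho\times\Gamma$ on a tube around $\Gamma$, with $|y|=\dist(\cdot,\Gamma)$. For small $\rho$ the metric on the tube is uniformly as close to the product metric as we wish.

Choose a smooth function $\vartheta:[0,\infty)\to[0,\pi]$ with $\vartheta=0$ near $0$, $\vartheta=\pi$ on $[1,\infty)$ and $|r\vartheta'(r)|\leq1$. The map
\[
 Q(y):=\Big(\frac y{|y|}\sin\vartheta(|y|),\ \cos\vartheta(|y|)\Big)
\]
generates $\pi_3(\Sp^3)$ and satisfies $|y|^2|\nabla Q|^2=(r\vartheta')^2+2\sin^2\vartheta\leq3$. If $m=2$ we replace $Q$ by its composition with the Hopf map. After a rotation, $Q=p$ for $|y|\geq1$.

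Embed $[0,1]\times D'$ in $\Gamma$. Let $\lambda:\Gamma\to[0,\rho/4]$ be smooth, positive near $\{0\}\times D'$ and zero near $\{1\}\times D'$, with $|\nabla\lambda|\leq1/10$. For $0<\beta\leq\rho/4$ set
\[
 \varphi_\beta(y,z):=Q\Big(\frac y{\lambda(z)+\beta}\Big)
\]
in the tube, and $\varphi_\beta:=\varphi$ outside. Define $\bar u$ in the same way with $\beta=0$, giving it the value $p$ where $\lambda=0$.

In the product metric we have $|\nabla_z\varphi_\beta|\leq|\nabla_y\varphi_\beta|/10$ and $|\nabla_y\varphi_\beta|^2\leq C|y|^{-2}$, with $C=3$ if $m=3$. This proves \eqref{eq:pointwise} for small $\rho$. The integral of $|y|^{-2}$ over the tube is $O(\rho)$, and $\varphi_\beta\to\bar u$ smoothly away from $\Gamma$. Hence the convergence holds in $H^1$, and $\|\bar u-\varphi\|_{H^1}<\delta$ for small $\rho$.

Finally consider the box $\{|y|\leq3\rho/4\}\times[0,1]\times D'$. The map $\bar u$ is smooth near the boundaries of its slices. On each such boundary it is a rescaling of $Q$ on one end face and equals $p$ elsewhere. So $\bar u$ has a defect.
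\end{proof}

\subsection{Non-uniqueness among Limits of Smooth Flows}\label{ssec:first}
\begin{theorem}\label{thm:first}
Let $M$ be a closed, connected Riemannian manifold of dimension $n\geq4$, let $m\in\{2,3\}$ and $k>m$. There is a set $\mathcal U\subset C^\infty(M;\Sp^m)$, open and dense in the $H^1$ topology, with the following property. For $u_0\in\mathcal U$, problem \eqref{eq:flow} with target $\Sp^k$ has weak solutions $u^\omega$, indexed by the unit vectors $\omega\in\R^{k-m}$, such that:
\begin{enumerate}
\item each $u^\omega$ satisfies \eqref{eq:EI} and is a limit of global smooth solutions whose data converge to $u_0$ in $C^\infty$;
\item for some $T_*>0$ they coincide on $[0,T_*]$, and for $t>T_*$ they are smooth and pairwise distinct;
\item none of them is a penalized solution.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathcal U$ consist of the smooth maps $u_0$ with $\|u_0-\bar u\|_{H^1}<T^n$ for some $\bar u$ with a defect and some $T\leq 1/3$ admitted by Lemma \ref{lem:persist}. This set is open, and it is dense by Lemma \ref{lem:tube}.

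Fix $u_0\in\mathcal U$. For small $\eps$, Lemma \ref{lem:persist} applies to the solutions $u_\eps$ with data \eqref{eq:tilt}. Proposition \ref{prop:height} on the interval $[T,3T/2]$ gives
\begin{equation}\label{eq:lift}
 \psi_\eps\geq\exp(-C/T)\qquad\text{on }M\times[3T/2,\infty),
\end{equation}
with $C$ independent of $\eps$. Let $u=(u',\psi)$ be a tilted solution. It inherits \eqref{eq:lift}, whereas penalized solutions stay in $\Sp^m$. We set $u^\omega:=(u',\psi\,\omega)$. This is the limit of the smooth solutions $(u_\eps',\psi_\eps\,\omega)$, which proves (1) and (3).

Let $T_*:=\inf\{t:\psi(\cdot,t)\not\equiv0\}\leq3T/2$. By continuous dependence, $u$ agrees with the smooth solution as long as the latter exists, and that solution takes values in $\Sp^m$. Hence $T_*>0$. Given $t>T_*$, there is $s<t$ with $\int\psi(s)>0$. By \eqref{eq:spread} and \eqref{eq:grad}, along our sequence $\psi_\eps$ is bounded below and $\nabla u_\eps$ is bounded near time $t$, uniformly in $\eps$. So $u$ is smooth and $\psi>0$ for $t>T_*$, which proves (2).
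\end{proof}

\begin{remark}
In particular, for $t>T_*$ the map sending data with global smooth solutions to the solution at time $t$ has no continuous extension to $u_0$, even from $C^\infty$ to $L^1$.
\end{remark}

\section{Compactness below the Bubbling Threshold}\label{sec:compact}
A weak limit of smooth flows need not be suitable, since energy may concentrate along harmonic two-spheres. We exclude this by a bound on $\Phi$. We use the following known fact: a smooth harmonic map $W:\R^2\to\Sp^k$ with $\int_{\R^2}|\nabla W|^2<8\pi$ is constant. Indeed, a non-constant one of finite energy extends to a branched minimal two-sphere \cite{SaU}, and such a sphere has area at least $4\pi$ \cite{Ba}.

\begin{proposition}[Strong Compactness]\label{prop:compact}
Let $T\leq1/3$ and $\Lambda<2$. Let $u_j:M\times[0,3T]\to\Sp^k$ be smooth solutions with $E(u_j(0))\leq E_0$ and
\begin{equation}\label{eq:entropy}
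 \Phi_{u_j}(x,t;r)\leq\Lambda\qquad\text{for }x\in M,\ 0<r^2\leq t\leq3T .
\end{equation}
If $t_j\leq2T$ and $\inf_jt_j>0$, then a subsequence of $u_j(t_j)$ converges in $H^1$.
\end{proposition}

\begin{proof}
For $t\leq2T$ and $r^2\leq T$, \eqref{eq:entropy} with center $(x,t+r^2)$ gives
\begin{equation}\label{eq:morrey}
 \int_{B_r(x)}|\nabla u_j(t)|^2\leq Cr^{n-2}.
\end{equation}
Since $G_\tau=2^{n/2}\exp(-\sigma/8\tau)G_{2\tau}$, for $r^2\leq\min(t,T)$ it also gives the tail bound
\begin{equation}\label{eq:tail}
 r^2\int_{\{\sigma(\cdot,x)\geq R^2r^2\}}|\nabla u_j(t-r^2)|^2\,G_{r^2}(\cdot,x)\leq C\exp(-R^2/8).
\end{equation}

\textbf{The concentration set.}
Pass to a subsequence along which the measures $|\nabla u_j(t_j-r^2)|^2dx$ converge weakly for all small rational $r$. Then $\widetilde\Phi_{u_j}(x,t_j;r)$ has a limit $\Psi(x,r)$ for every $x$, and this limit is non-decreasing in $r$. Put
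\[
 \Theta(x):=\inf_r\Psi(x,r),\qquad\Sigma:=\{\Theta>0\}.
\]

Let $\Theta(x)=0$. For $(x',t')\in P_{r/2}(x,t_j)$ define $r'\in[r/2,r]$ by $t'-r'^2=t_j-r^2$. By \eqref{eq:tail}, for fixed $R$ and small $r$,
\[
 \widetilde\Phi_{u_j}(x',t';r')\leq C_R\,\widetilde\Phi_{u_j}(x,t_j;r)+C\exp(-R^2/8).
\]
Choosing first $R$ and then $r$, we make this less than $\eps_0$ for all large $j$. By Lemma \ref{lem:mono}, $\nabla u_j$ is bounded on $P_{r/4}(x,t_j)$. So $u_j(t_j)$ is locally precompact in $C^1$ on an open set containing $M\setminus\Sigma$.

It therefore suffices to show that $\Hm^{n-2}(\Sigma)=0$. Indeed, the complement of this open set can then be covered by finitely many balls with $\sum r_i^{n-2}$ arbitrarily small, and by \eqref{eq:morrey} these balls carry little energy, uniformly in $j$. Suppose to the contrary that $\Hm^{n-2}(\{\Theta\geq\eps_1\})>0$ for some $\eps_1>0$.

\textbf{A first blow-up.}
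For each $i\geq1$ there is an integer $l_i$ such that
\[
 S_i:=\{x:\ \Theta(x)\geq\eps_1,\ \Psi(x,1/l_i)\leq\Theta(x)+1/i\}
\]
has positive $\Hm^{n-2}$ measure. At almost every point of a set, the upper density of its Hausdorff content is bounded below by a dimensional constant \cite[2.10.19]{Fe}. So there are $x_i\in S_i$ and $r_i\leq1/(il_i)$ with
\[
 \Hm^{n-2}_\infty(S_i\cap B_{r_i}(x_i))\geq c\,r_i^{n-2}.
\]
A subset of the unit ball with content at least $c$ does not lie in a thin neighborhood of an $(n-3)$-plane. Identifying $T_{x_i}M$ isometrically with $\R^n$, we thus find points $\exp_{x_i}(r_ia_i^l)\in S_i$, $1\leq l\leq n-2$, such that along a subsequence $a^l_i\to a^l$, with $a^1,\dots,a^{n-2}$ linearly independent. Put $a_i^0=a^0=0$.

Choose $j=j_i$ so large that at each of these $n-1$ points $\widetilde\Phi_{u_j}(\cdot,t_j;r)$ differs from $\Theta$ by at most $2/i$ for all $r\in[r_i/i,ir_i]$. The maps
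\[
 v_i(x,t):=u_j\big(\exp_{x_i}(r_ix),\ t_j+r_i^2t\big)
\]
solve \eqref{eq:flow} on domains exhausting $\R^n\times(-\infty,0]$, for metrics which converge smoothly to the Euclidean one. By \eqref{eq:MF} and \eqref{eq:morrey},
\[
 2t\,\partial_tv_i+(x-a^l)\cdot\nabla v_i\to0\quad\text{in }L^2_{loc}(\R^n\times(-\infty,0)),\qquad0\leq l\leq n-2 .
\]
Write $x=(y,z)\in\R^2\times\R^{n-2}$, where the second factor is spanned by the $a^l$. Taking differences we find
\begin{equation}\label{eq:split}
 F_i:=|\nabla_zv_i|^2+|2t\,\partial_tv_i+x\cdot\nabla v_i|^2\to0\quad\text{in }L^1_{loc}(\R^n\times(-\infty,0)).
\end{equation}

\textbf{Absence of bubbles.}
We claim that $\nabla v_i$ is locally bounded on $\{t<0\}$. Otherwise, along a subsequence, $|\nabla v_i(y_i,z_i,s_i)|\to\infty$ at points converging to some $(y_*,z_*,s_*)$ with $s_*<0$. Integrate $F_i$ over $|y-y_*|<2$ and restrict the result to a fixed small neighborhood of $(z_*,s_*)$. Let $F_i^*(z,t)$ be the parabolic maximal function of this restriction. By \eqref{eq:split} and the weak $(1,1)$ inequality there are $d_i\to0$ and points $(z_i',s_i')$ with
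\[
 |z_i-z_i'|\leq d_i,\qquad0\leq s_i'-s_i\leq d_i^2,\qquad F_i^*(z_i',s_i')\to0 .
\]

Let $\rho_i(y)$ be the largest $\rho\leq1$ such that $|\nabla v_i|\leq1/\rho$ on the Euclidean cylinder $P_\rho(y,z_i',s_i')$. This function is positive and continuous, and $\rho_i(y_i)\to0$. Let $y_i'$ maximize $(1-|y-y_i|)/\rho_i(y)$ over $|y-y_i|\leq1$. The maximum $R_i$ tends to infinity, $\ell_i:=\rho_i(y_i')$ tends to zero, and $\rho_i(y)\geq\ell_i/2$ for $|y-y_i'|\leq R_i\ell_i/2$. Set
\[
 w_i(x,t):=v_i\big((y_i',z_i')+\ell_ix,\ s_i'+\ell_i^2t\big).
\]
Near the point in question we have $|\partial_tv_i|^2\leq C(F_i+|\nabla v_i|^2)$. Together with \eqref{eq:morrey} this gives, for fixed $R$,
\begin{equation}\label{eq:static}
 \int_{P_R(0,0)}\big(|\nabla_zw_i|^2+|\partial_tw_i|^2\big)\leq CR^n\big(F_i^*(z_i',s_i')+\ell_i^2\big)\to0 .
\end{equation}
Hence a subsequence of $w_i$ converges weakly in $H^1_{loc}(\R^n\times(-\infty,0))$ to a map $W=W(y)$.

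On each compact subset of the slab $\{|z|<1/2,\ -1/4<t<0\}$ we eventually have $|\nabla w_i|\leq2$. So the convergence is smooth there, and $W$ is a smooth harmonic map on $\R^2$. By \eqref{eq:entropy} and lower semicontinuity,
\[
 \frac1R\int_R^{2R}\frac1{4\pi}\int_{\R^2}|\nabla W|^2\exp\Big(-\frac{|y|^2}{4\tau}\Big)\,dy\,d\tau\leq\Lambda\qquad\text{for all }R>0 .
\]
Thus $\int_{\R^2}|\nabla W|^2\leq4\pi\Lambda<8\pi$, and $W$ is constant.

Pass to a subsequence along which $|\nabla w_i|^2dx\,dt$ converges weakly on $\{t<0\}$ to a measure $\nu$. This measure vanishes on the slab. For $\chi\in C_c^\infty(\{t<0\})$ we pass to the limit in \eqref{eq:LE}, and in the time integral of \eqref{eq:ST} with $\xi=\chi\,\partial_{z^l}$. By \eqref{eq:static} we obtain
\[
 \int\partial_t\chi\,d\nu=0,\qquad\int\partial_{z^l}\chi\,d\nu=0 .
\]
So $\nu$ is invariant under translations in $z$ and $t$, and therefore $\nu=0$.

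Along a further subsequence there is thus a time $t<-100$ at which $\nabla w_i\to0$ in $L^2_{loc}(\R^n)$. By \eqref{eq:tail} and \eqref{eq:MF}, in the units of $w_i$ the quantity $\Phi$ tends to zero uniformly for centers in $P_8(0,0)$ and radii at most $5$. Lemma \ref{lem:mono}(2) gives $|\nabla w_i|\leq1/2$ on $P_2(0,0)$ for large $i$. This means $\rho_i(y_i')\geq2\ell_i$, which contradicts the definition of $\ell_i$. The claim is proved.

\textbf{Conclusion.}
By the claim and \eqref{eq:split}, a subsequence of $v_i$ converges locally smoothly on $\{t<0\}$ to a map $U(y/\sqrt{-t})$, where
\[
 \Delta U+|\nabla U|^2U=\tfrac12\,y\cdot\nabla U\qquad\text{on }\R^2 .
\]
By \eqref{eq:morrey} the map $U$ has finite energy. Since $\Theta(x_i)\geq\eps_1$, it follows from \eqref{eq:tail} that $U$ is not constant. Multiply the equation by $\chi(y/R)\,y\cdot\nabla U$, where $\chi$ is a non-negative cut-off equal to $1$ on the unit disk. In two dimensions, integration by parts on the left leaves only terms containing $\nabla\chi$. Hence
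\[
 \int_{|y|<R}|y\cdot\nabla U|^2\,dy\leq C\int_{|y|>R}|\nabla U|^2\,dy\to0\qquad\text{as }R\to\infty .
\]
So $U$ is constant along rays. Being smooth, it is constant, which is a contradiction.
\end{proof}

\section{Non-uniqueness of Suitable Solutions}\label{sec:final}
We can now answer Struwe's question for smooth data.

\begin{theorem}\label{thm:second}
Let $M$ be a closed, connected Riemannian manifold of dimension $n\geq4$, and let $k\geq4$. Given $\varphi\in C^\infty(M;\Sp^3)$ and $\delta>0$, there is $u_0\in C^\infty(M;\Sp^3)$ with $\|u_0-\varphi\|_{H^1}<\delta$ for which the conclusions of Theorem \ref{thm:first} hold with $T_*<\delta$ and every $u^\omega$ is suitable. Moreover, the approximating smooth solutions converge to $u^\omega$ in $H^1$, locally uniformly in time.

In particular, there are smooth data of arbitrarily small energy with at least two suitable solutions, and with a continuum of them if $k\geq5$.
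\end{theorem}
\begin{proof}
Take $\bar u$, $\varphi_\beta$ and $\Gamma$ from Lemma \ref{lem:tube} with $m=3$. For the Euclidean heat kernel on $\R^3$ we have
\[
 \sup_{y_0}\ \tau\int_{\R^3}|y|^{-2}(4\pi\tau)^{-3/2}\exp\Big(-\frac{|y-y_0|^2}{4\tau}\Big)dy=\frac12 .
\]
Indeed, the supremum is attained at $y_0=0$, because both functions in the convolution are radially decreasing. At small scales $M$ and $\Gamma$ converge uniformly to their tangent spaces, and the Gaussian tails are controlled by $\int_{B_r}\dist(\cdot,\Gamma)^{-2}\leq Cr^{n-2}$. Hence
\[
 \limsup_{\tau\to0}\ \sup_{x_0\in M}\ \tau\int\dist(\cdot,\Gamma)^{-2}\,G_\tau(\cdot,x_0)\leq\frac12 .
\]

Consider smooth solutions whose data satisfy the pointwise bound \eqref{eq:pointwise}. Their energies are uniformly bounded, and $\widetilde\Phi(x,t;\sqrt t)\leq7/4+o(1)$ uniformly as $t\to0$. By \eqref{eq:MF} they all satisfy \eqref{eq:entropy} with $\Lambda=15/8$, provided $T$ is small. Fix such a $T<\min(\delta/2,1/3)$ which is also admitted by Lemma \ref{lem:persist}. Then fix $\beta$ so small that $u_0:=\varphi_\beta$ satisfies
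\[
 \|u_0-\bar u\|_{H^1}<T^n,\qquad\|u_0-\varphi\|_{H^1}<\delta .
\]
The proof of Theorem \ref{thm:first} applies to $u_0$ and gives $T_*\leq3T/2<\delta$.

Tilting does not increase $|\nabla u_0|$, so the solutions $u_\eps$ satisfy \eqref{eq:entropy}. They are also uniformly smooth on a short initial time interval. By Proposition \ref{prop:compact} the set $\{u_\eps(t):0<\eps<1,\ 0\leq t\leq2T\}$ is therefore precompact in $H^1$. For $t\geq2T$ and small $\eps$, all derivatives of $u_\eps$ are uniformly bounded by \eqref{eq:lift} and \eqref{eq:grad}. Hence the convergence to the tilted solution holds in $H^1$, locally uniformly in time, and the limit is continuous in $H^1$.

Finally, $\partial_tu_\eps$ converges weakly in $L^2$. In \eqref{eq:LE}, \eqref{eq:MF} and the time-integrated form of \eqref{eq:ST}, the terms that are quadratic in $u_t$ are lower semicontinuous, and all other terms converge. So the tilted solution is suitable, and the same is true of each $u^\omega$. The last assertion follows by taking $\varphi$ constant.
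\end{proof}

\begin{remark}
The solutions $u^\omega$ differ by isometries of the target which fix $u_0$. No admissibility criterion that respects these isometries can accept one of them and reject another.

The theorems leave open the case $n=3$, in which there are no defects of codimension four, and the target $\Sp^2$. They concern data with values in a great subsphere and make no assertion about generic data in $C^\infty(M;\Sp^k)$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:mono}}\label{app:mono}
\begin{proof}
(1) Write $G=G_\tau(\cdot,x_0)$ and $\Phi=\tau\int eG$. Combining \eqref{eq:LE} for $\chi=G$ with \eqref{eq:ST} for $\xi=\nabla G$ gives
\begin{align*}
 \frac{d\Phi}{dt}={}&-2\tau\int|u_t+du(\nabla\log G)|^2G+\tau\int e\,(\partial_t+\Delta)G\\
 &-2\tau\int\Big(\nabla^2\log G+\frac g{2\tau}\Big)(\nabla u,\nabla u)\,G .
\end{align*}
Near $x_0$ we have $|\nabla\sigma|^2=4\sigma$ and $|\nabla^2\sigma-2g|\leq C\sigma$, and
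\[
 (\partial_t+\Delta)G=\frac{2n-\Delta\sigma}{4\tau}\,G,\qquad\nabla^2\log G+\frac g{2\tau}=\frac{2g-\nabla^2\sigma}{4\tau}.
\]
Away from $x_0$ the function $\tau^{-2}G$ is bounded. So the last two terms are at most $C\int e\,(\sigma G+1)$. Distinguishing the cases $\sigma\leq\sqrt\tau$ and $\sigma>\sqrt\tau$ shows that $\sigma G\leq\sqrt\tau\,G+C$. Therefore
\[
 \frac{d\Phi}{dt}\leq-2\tau\int|u_t+du(\nabla\log G)|^2G+C\tau^{-1/2}\Phi+CE_0,
\]
and \eqref{eq:MF} follows by integration.

(2) Suppose $|\nabla u(x_0,t_0)|>2/r$. Let $d(x,t):=\max(\dist(x,x_0),\sqrt{t_0-t})$, and let $(x_1,t_1)$ maximize $(r-d)|\nabla u|$ over $P_r(x_0,t_0)$. Then $s:=1/|\nabla u(x_1,t_1)|$ is less than $(r-d(x_1,t_1))/2$. Hence $P_s(x_1,t_1)\subset P_r(x_0,t_0)$, and $|\nabla u|\leq2/s$ on $P_s(x_1,t_1)$. By interior estimates, $|\nabla u|\geq1/(2s)$ on $P_{cs}(x_1,t_1)$. So $\Phi_u(x_1,t_1;cs)$ is bounded below by a positive constant depending only on $M$ and $k$. We choose $\eps_0$ smaller than this constant.
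\end{proof}

\section{Proof of Lemma \ref{lem:weighted}}\label{app:weighted}
\begin{proof}
We set
\[
 w:=f^\kappa\psi^{-\gamma},\qquad X:=\nabla\log f,\qquad Y:=\nabla\log\psi,\qquad Z:=\nabla\log w=\kappa X-\gamma Y,
\]
\[
 I:=\int wf^2,\qquad J:=\int wf^4,\qquad N:=\int wf^2\big(|X|^2+|Y|^2\big).
\]
Since $\gamma\leq\kappa$, we have $|Z|^2\leq2\kappa^2(|X|^2+|Y|^2)$. The claim is that $I'+cJ\leq CI$. Differentiation gives
\[
 I'=(2+\kappa)A-\gamma S,\qquad A:=\int wf\,\partial_tf,\qquad S:=\int wf^2\,\partial_t\log\psi .
\]

We have $f\partial_tf=\nabla u\cdot\nabla u_t$ and $u_t\cdot\Delta u=|u_t|^2$. Integrating by parts we find
\begin{equation}\label{eq:A}
 A=-\int w\big(|u_t|^2+u_t\cdot du(Z)\big)\leq\frac14\int wf^2|Z|^2\leq\frac{\kappa^2}2N .
\end{equation}

The second equation in \eqref{eq:fpsi} reads $\partial_t\log\psi=\dv Y+|Y|^2+f^2-1$. Hence
\[
 S=\int wf^2\big(|Y|^2-2X\cdot Y-Y\cdot Z\big)+J-I .
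\]
Multiplying the inequality in \eqref{eq:fpsi} by $wf$ and integrating gives
\[
 \theta J\geq A+\int wf^2\big(|X|^2+X\cdot Z\big)-CI .
\]
Let $b:=1+1/n$, so that $J=n^{-2}J+b\theta J$. The last two displays combine to
\[
 S\geq\int wf^2\big(b|X|^2-2X\cdot Y+|Y|^2+(bX-Y)\cdot Z\big)+n^{-2}J+bA-CI .
\]
As $b>1$, the form $b|X|^2-2X\cdot Y+|Y|^2$ is positive definite. For small $\kappa$ the integral is therefore at least $c_nN$, where $c_n>0$ depends only on $n$.

Since $0<2+\kappa-b\gamma\leq3$, we conclude from \eqref{eq:A} that
\begin{align*}
 I'&\leq(2+\kappa-b\gamma)A-\gamma c_nN-\gamma n^{-2}J+CI\\
 &\leq\Big(\frac32\kappa^2-\frac{c_n}{16}\kappa\Big)N-\gamma n^{-2}J+CI .
\end{align*}
The coefficient of $N$ is non-positive if $\kappa\leq c_n/24$. This proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} J.~L.~M. Barbosa, \emph{On minimal immersions of $S^2$ into $S^{2m}$}, Trans. Amer. Math. Soc. 210 (1975).

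\bibitem{BDP} M. Bertsch, R. Dal Passo and A. Pisante, \emph{Point singularities and nonuniqueness for the heat flow for harmonic maps}, Comm. Partial Differential Equations 28 (2003).

\bibitem{BDH} M. Bertsch, R. Dal Passo and R. van der Hout, \emph{Nonuniqueness for the heat flow of harmonic maps on the disk}, Arch. Ration. Mech. Anal. 161 (2002).

\bibitem{BCGS} F. Bethuel, J.-M. Coron, J.-M. Ghidaglia and A. Soyeur, \emph{Heat flows and relaxed energies for harmonic maps}, in: Nonlinear diffusion equations and their equilibrium states 3, Birkh\"auser, 1992.

\bibitem{BB} P. Biernat and P. Bizo\'n, \emph{Shrinkers, expanders, and the unique continuation beyond generic blowup in the heat flow for harmonic maps between spheres}, Nonlinearity 24 (2011).

\bibitem{Ch} Y. Chen, \emph{The weak solutions to the evolution problems of harmonic maps}, Math. Z. 201 (1989).

\bibitem{CD} Y. Chen and W.-Y. Ding, \emph{Blow-up and global existence for heat flows of harmonic maps}, Invent. Math. 99 (1990).

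\bibitem{CS} Y. Chen and M. Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. 201 (1989).

\bibitem{C} J.-M. Coron, \emph{Nonuniqueness for the heat flow of harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{F} A. Freire, \emph{Uniqueness for the harmonic map flow from surfaces to general targets}, Comment. Math. Helv. 70 (1995).

\bibitem{GGM} P. Germain, T.-E. Ghoul and H. Miura, \emph{On uniqueness for the harmonic map heat flow in supercritical dimensions}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{GR} P. Germain and M. Rupflin, \emph{Selfsimilar expanders of the harmonic map flow}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).

\bibitem{Ha} R.~S. Hamilton, \emph{Monotonicity formulas for parabolic flows on manifolds}, Comm. Anal. Geom. 1 (1993).

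\bibitem{Ho} M.-C. Hong, \emph{Some new examples for nonuniqueness of the evolution problem of harmonic maps}, Comm. Anal. Geom. 6 (1998).

\bibitem{I} T. Ilmanen, \emph{Lectures on mean curvature flow and related equations}, ICTP, Trieste, 1995.

\bibitem{JK} W. J\"ager and H. Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. 343 (1983).

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{Li} X. Li, \emph{Existence of expanding harmonic map flows to hemispheres}, arXiv:2602.08932 (2026).

\bibitem{L} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999).

\bibitem{LW} F.-H. Lin and C.-Y. Wang, \emph{Harmonic and quasi-harmonic spheres}, Comm. Anal. Geom. 7 (1999).

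\bibitem{SaU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).

\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{Regularity of minimizing harmonic maps into the sphere}, Invent. Math. 78 (1984).

\bibitem{S} M. Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. 28 (1988).

\bibitem{T} P. Topping, \emph{Reverse bubbling and nonuniqueness in the harmonic map flow}, Int. Math. Res. Not. (2002).

\bibitem{Wh} B. White, \emph{Infima of energy functionals in homotopy classes of mappings}, J. Differential Geom. 23 (1986).

\bibitem{W} K. Widmayer, \emph{Non-uniqueness of weak solutions to the wave map problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).

\end{thebibliography}
\end{document}
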